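# SURJECTIVITY OF THE EXPONENTIAL MAP, NILPOTENT CENTRALIZERS AND COADJOINT ORBITS

Claude

*Autonomous unpublished manuscript*

# Introduction

The surjectivity of the exponential map has been studied since Engel and Study, mostly one class of groups at a time: solvable, semisimple, algebraic. The terminology is as follows: *a real Lie group is exponential if its exponential map is surjective, and weakly exponential if this map has dense image.*

This work shows that the criterion by centralizers of nilpotent elements, known for algebraic and splittable groups, holds for every connected Lie group. It also gives a second criterion, of a symplectic nature. The tools are the Jordan decomposition, Levi subgroups, and a count in the Grothendieck ring of varieties.

There are four chapters. The first turns the existence of a logarithm into a question on Levi subgroups. The second compares the Levi subgroups that occur in different families of stabilizers. The third proves the criteria, and the fourth draws some consequences. I describe each in turn.

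**Chapter 1. Generalities**

After passing to the universal cover and enlarging the Lie algebra $\mathfrak g$ to an algebraic Lie algebra $\mathfrak a$, each group element has a Jordan decomposition $\sigma\exp N$. For fixed $\sigma$, the existence of a logarithm depends only on a Levi subgroup of the centralizer of $N$ (cf. Lemmas 1.2.2 and 1.2.3). In general $N$ lies in $\mathfrak a$ but not in $\mathfrak g$, and this is the main difficulty.

**Chapter 2. Levi subgroups of stabilizers**

For a connected real linear algebraic group, I prove two exchange properties (cf. Theorem 2.1.2). The first replaces a nilpotent element by a nilpotent element of the derived algebra, while keeping a Levi subgroup of its centralizer. The second says that a representation and its dual have the same Levi subgroups of stabilizers.

The models for these statements come from finite groups: the double counting of commuting pairs, Brauer's permutation lemma, and the theory of coprime actions ([Is], Chapters 6 and 13). Commuting pairs have been counted in the Grothendieck ring in [Br-Mo]. The orbits of a representation and of its dual are compared in [Py], when they are finite in number. The passage from the Grothendieck ring to real points uses the virtual Poincaré polynomial of McCrory and Parusiński ([Mc-Pa]).

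**Chapter 3. Exponential groups**

In 1957, J. Dixmier and M. Saito determined the simply connected solvable groups which are exponential ([Di], [Sa]). Weak exponentiality is understood through the work of K. H. Hofmann and A. Mukherjea ([Ho-Mu]) and of K.-H. Neeb ([Ne]).

For $X\in\mathfrak g$, put $Z(X,G)=\{g\in G\mid \mathrm{Ad}(g)X=X\}$. In 1995, D. Ž. Đoković and Nguyen Q. Thang proved the following for the identity component $G$ of a real algebraic group ([Dj-Ng]):

*$G$ is exponential if and only if $Z(X,G)$ is weakly exponential for every nilpotent $X$.*

In 1998, M. Wüstner extended this to all semisimple groups and to splittable groups, where Jordan components remain in the Lie algebra ([Wü1]). He also obtained a related criterion for solvable groups ([Wü2]). Other classes, and the analogous question for power maps, are treated in [Da-Mc], [Cha] and [Da-Ma]. The problem for an arbitrary connected Lie group is the subject of the report [Dj-Ho], and it is recorded as unsolved in [Wü3].

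The main result is the following (cf. Theorem 3.1).

*For a connected real Lie group $G$, these conditions are equivalent:*

(i) *$G$ is exponential.*

(ii) *$Z(X,G)$ is weakly exponential for every ad-nilpotent $X\in\mathfrak g$.*

(iii) *$Z(X,G)$ is weakly exponential for every ad-nilpotent $X\in[\mathfrak g,\mathfrak g]$.*

(iv) *The coadjoint stabilizer $G_f$ is connected for every $f\in\mathfrak g^*$.*

Nothing is assumed on the radical, the centre or the linearity of $G$. For simply connected solvable groups, the implication (i) ⇒ (iv) is a classical ingredient of the orbit method ([Be]). The arguments with regular elements in this chapter are of a standard kind ([Bo], [Ho], [Ne]); the new ingredient is Chapter 2.

**Chapter 4. Consequences and an example**

A simply connected Lie group is exponential exactly when all its coadjoint orbits are simply connected (cf. Corollary 4.2). A semidirect product $L\ltimes V$ is exponential exactly when all the stabilizers $L_f$, $f\in V^*$, are exponential (cf. Corollary 4.3). An example shows that exponentiality can be lost when a group is enlarged to a splittable one.

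# Chapter 1

# Generalities

## 1.1 Levi subgroups

Algebraic groups are linear, are defined over a field $k$ of characteristic zero, and may be disconnected. The Lie algebra of a group is denoted by the corresponding gothic letter. A subscript denotes a stabilizer, and a superscript denotes a set of fixed points.

**Definition 1.1.1.** *Let $B$ be an algebraic group with unipotent radical $U$. A Levi subgroup of $B$ is a reductive subgroup $R$ such that $B=R\ltimes U$.*

**Theorem 1.1.2.** [Mo] *Every reductive $k$-subgroup of $B$ is contained in a Levi $k$-subgroup. Two Levi $k$-subgroups are conjugate under $U(k)$.*

The Levi subgroups are therefore the maximal reductive subgroups. Each of them contains all central semisimple elements of $B$.

**Lemma 1.1.3.** *Let $R'$ be a Levi subgroup of $B$. Write $\mathfrak u=\mathfrak u^{R'}\oplus\mathfrak m$, where $\mathfrak m$ is the sum of the nontrivial simple $R'$-submodules.*

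(i) *If $u\in U$ and $r\in R'\cap uR'u^{-1}$, then $u$ commutes with $r$.*

(ii) *Let $R$ be a closed subgroup of $R'$. Over every extension of $k$, the map $m\mapsto e^mR'e^{-m}$ is a bijection from $\mathfrak m^R$ onto the set of Levi subgroups containing $R$.*

(iii) *For $X\in\mathfrak r'$ and $Z\in\mathfrak u$, the element $X+Z$ is nilpotent if and only if $X$ is nilpotent, and then $X\in[\mathfrak r',\mathfrak r']$. In particular, the nilpotent elements of $\mathfrak b^{R'}$ form the space $\mathfrak u^{R'}$.*

PROOF. (i) The element $u^{-1}rur^{-1}$ lies in $U\cap R'=\{1\}$.

(ii) By Theorem 1.1.2 and (i), the Levi subgroups containing $R$ are the $uR'u^{-1}$ with $u\in U^R$. Again by (i), $u$ is unique up to right multiplication by $U^{R'}$.

Each term of the lower central series of $\mathfrak u$ is $R'$-stable, so it is the sum of its intersections with $\mathfrak m$ and $\mathfrak u^{R'}$. It follows that $(m,z)\mapsto e^me^z$ is an isomorphism of varieties $\mathfrak m\times\mathfrak u^{R'}\to U$. It is $R'$-equivariant, so it restricts to an isomorphism $\mathfrak m^R\times\mathfrak u^{R'}\to U^R$.

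(iii) In a faithful representation of $B$, the ideal $\mathfrak u$ acts by zero on the composition factors. This gives the equivalence. The centre of $\mathfrak r'$ consists of semisimple elements, which gives the remaining assertions. ∎

## 1.2 Jordan decomposition and logarithms

Let $G$ be a connected real Lie group. Write $G=\widetilde G/\Gamma$, with $\widetilde G$ simply connected and $\Gamma$ discrete and central. By Ado's theorem we may assume $\mathfrak g\subset\mathfrak{gl}(E)$.

Let $A$ be the smallest real algebraic subgroup of $GL(E)$ whose Lie algebra $\mathfrak a$ contains $\mathfrak g$. It is Zariski connected, and $[\mathfrak a,\mathfrak a]=[\mathfrak g,\mathfrak g]$ ([Che]). An endomorphism of $E$ which commutes with $\mathfrak g$ commutes with $A$. For elements of $\mathfrak a$, the words semisimple and nilpotent refer to the action on $E$. We write
$$\pi:\mathfrak a\longrightarrow Q=\mathfrak a/[\mathfrak a,\mathfrak a]$$
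for the projection. It is $A$-invariant.

Let $\widetilde A$ be the simply connected Lie group with Lie algebra $\mathfrak a$, and let $\rho:\widetilde A\to A(\mathbb R)$ be the natural homomorphism. Let $p:\widetilde A\to\mathfrak a/\mathfrak g$ be the homomorphism with $p(\exp X)=X+\mathfrak g$. Its target is contractible, so its kernel is connected and simply connected. We identify this kernel with $\widetilde G$. For $\gamma\in\Gamma$, the matrix $\rho(\gamma)$ commutes with $\mathfrak g$, so $\gamma$ is central in $\widetilde A$.

Call $\sigma\in\widetilde A$ semisimple if $\rho(\sigma)$ is. Every $g\in\widetilde A$ has a unique *Jordan decomposition*
$$g=\sigma\exp N,\qquad \sigma\text{ semisimple},\quad N\in\mathfrak a^\sigma\text{ nilpotent}.$$
Here $e^N$ is the unipotent part of $\rho(g)$, and $\mathfrak a^\sigma$ is the fixed space of $\mathrm{Ad}(\sigma)$. For $\gamma\in\Gamma$ we write this decomposition as $\gamma=\gamma_s\exp N_\gamma$. Both $\gamma_s$ and $N_\gamma$ are central. Hence the Jordan decomposition of $g\gamma$ is $(\sigma\gamma_s)\exp(N+N_\gamma)$.

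**Definition 1.2.1.** *For $\sigma$ semisimple, put*
$$\Sigma(\sigma)=\{S\in\mathfrak a\text{ semisimple}\mid \exp S=\sigma\gamma_s\text{ for some }\gamma\in\Gamma\}.$$

This set is contained in $\mathfrak a^\sigma$. It is stable under $\mathrm{Ad}(\exp Z)$ for all $Z\in\mathfrak a^\sigma$.

**Lemma 1.2.2.** *Let $g=\sigma\exp N$ belong to $\widetilde G$.*

(i) *If $S\in\Sigma(\sigma)$ and $\exp S=\sigma\gamma_s$, then $X=S+N+N_\gamma$ lies in $\mathfrak g$. If moreover $[S,N]=0$, then $\exp X=g\gamma$.*

(ii) *If $g\gamma=\exp X$ with $\gamma\in\Gamma$ and $X\in\mathfrak g$, then the semisimple part of $X$ lies in $\Sigma(\sigma)\cap\mathfrak a_N$.*

*Thus the image of $g$ in $G$ is an exponential if and only if $\Sigma(\sigma)$ meets $\mathfrak a_N$.*

PROOF. For (i), apply $p$ to $g\gamma=\exp S\,\exp(N+N_\gamma)$. For (ii), let $X=X_s+X_n$ be the Jordan decomposition in $\mathfrak a$. By uniqueness, $\exp X_s=\sigma\gamma_s$ and $X_n=N+N_\gamma$. ∎

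**Lemma 1.2.3.** *Let $B$ be a real algebraic subgroup of $A$, and let $R$ be a real Levi subgroup of $B$ containing $\rho(\sigma)$. If $\Sigma(\sigma)$ meets $\mathfrak b$, then it meets $\mathfrak r$.*

PROOF. Let $S\in\Sigma(\sigma)\cap\mathfrak b$. The commuting semisimple matrices $\rho(\sigma)$ and $e^{tS}$, $t\in\mathbb R$, generate a group with reductive Zariski closure. This closure lies in $e^ZRe^{-Z}$ for some real $Z\in\mathfrak u$. By Lemma 1.1.3(i), $Z\in\mathfrak a^\sigma$. Therefore $\mathrm{Ad}(\exp(-Z))S$ lies in $\Sigma(\sigma)\cap\mathfrak r$. ∎

**Lemma 1.2.4.** *Let $\sigma$ be semisimple. There is $\varepsilon>0$ with the following property. Let $T\in\mathfrak a^\sigma$ be semisimple, with eigenvalues of modulus less than $\varepsilon$. Then every $S\in\Sigma(\sigma\exp T)$ commutes with $T$, and $S-T\in\Sigma(\sigma)$.*

PROOF. Choose $\varepsilon$ so that $(\lambda,\mu)\mapsto\lambda e^\mu$ is injective for $\lambda$ in the spectrum of $\rho(\sigma)$ and $|\mu|<\varepsilon$. Then $T$ is a polynomial in $\rho(\sigma)e^T$. The element $S$ commutes with $\rho(\sigma)e^T$, hence with $T$. So $S-T$ is semisimple, and $\exp(S-T)=\sigma\gamma_s$ for some $\gamma\in\Gamma$. ∎

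# Chapter 2

# Levi subgroups of stabilizers

## 2.1 The exchange theorem

In this chapter $A\subset GL(E)$ is any Zariski connected real algebraic group, and $\pi:\mathfrak a\to Q$ is as above. Modules are rational and finite dimensional.

**Definition 2.1.1.** *Let $R$ be a real reductive subgroup of $A$, and let $\nu\in Q$. A real vector $v$ of an $A$-module is of type $(R,\nu)$ if*

(i) *$R$ is a Levi subgroup of $A_v$;*

(ii) *$\mathfrak a_v$ contains a real nilpotent element $N$ with $\pi(N)=\nu$.*

**Remark.** In (ii) one can always take $N$ fixed by $R$. Indeed, apply Lemma 1.1.3 to $A_v$, and write $N=X+m+Z$ with $X\in\mathfrak r$, $m\in\mathfrak m$ and $Z\in\mathfrak u^R$. Then $\pi(X)=0$ because $X\in[\mathfrak r,\mathfrak r]$, and $\pi(m)=0$ because $\pi$ is invariant. So $N$ may be replaced by $Z$.

**Theorem 2.1.2.** *Let $R$ be a real reductive subgroup of $A$, and let $\nu,\nu'\in Q$.*

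(a) *The coset $\pi^{-1}(\nu')$ contains a nilpotent element of type $(R,\nu)$ if and only if the coset $\pi^{-1}(\nu)$ contains a nilpotent element of type $(R,\nu')$.*

(b) *A real $A$-module $M$ contains a vector of type $(R,\nu)$ if and only if $M^*$ does.*

The proof occupies the next two sections.

## 2.2 Constructible families

Let $K_0(k)$ be the Grothendieck ring of $k$-varieties. A constructible set $Y$ has a class $[Y]$ in it, obtained by cutting $Y$ into locally closed pieces. We use three known facts.

**(K1)** A map with constructible graph which is bijective on geometric points preserves classes. In characteristic zero, such a map is a piecewise isomorphism.

**(K2)** Let $Y$ and $Y'$ be constructible sets over a base $S$. If $[Y_s]=[Y'_s]$ in $K_0(\kappa(s))$ for every scheme-theoretic point $s$ of $S$, then $[Y]=[Y']$. Indeed, the finitely many relations which give the equality at a generic point spread to an open set, and one concludes by Noetherian induction (see [CL-Lo], §1.1).

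**(K3)** There is an additive map $\beta:K_0(\mathbb R)\to\mathbb Z[q]$ such that $\beta[Y]\neq0$ if and only if $Y(\mathbb R)\ne\emptyset$. It is the virtual Poincaré polynomial of $Y(\mathbb R)$. For a nonempty real algebraic variety, this polynomial has degree equal to the dimension and positive leading coefficient ([Mc-Pa]).

**Lemma 2.2.1.** *Let $W$ be a real $A$-module. There is a constructible set $\mathcal L$ over $\mathbb R$ which parametrizes, without repetition, the Levi subgroups of the stabilizers of the geometric points of $W$. These subgroups have a bounded number of components. For $R,R'\in\mathcal L$, the following conditions are constructible:*

- *$R\subset R'$;*
- *$R$ fixes a given vector of $W$ or of $\mathfrak a$;*
- *a given nilpotent element lies in $\mathfrak r$;*
- *$R$ is a Levi subgroup of $A_v$, for $v\in W$.*

PROOF. Take an irreducible subvariety of $W$. By Theorem 1.1.2, the stabilizer of its generic point has a Levi decomposition over the function field. This decomposition spreads to a dense open subset. By Noetherian induction, finitely many algebraic families of subgroups supply one Levi subgroup of each stabilizer.

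The members of these families have a bounded number of components. They are cut out in $GL(E)$ by polynomials of degree at most some fixed $d$. The same bounds hold for their conjugates, hence for all the Levi subgroups in question.

Attach to each such subgroup the space of polynomials of degree at most $d$ which vanish on it. This space determines the subgroup. By Chevalley's theorem, the spaces so obtained form a constructible subset $\mathcal L$ of a finite union of Grassmannians.

A nilpotent $X$ lies in $\mathfrak r$ if and only if $e^{tX}\in R$ for all $t$. The group $R$ is a Levi subgroup of $A_v$ if and only if it is maximal among the members of $\mathcal L$ which fix $v$. So all four conditions are first order over an algebraically closed field, and hence constructible. ∎

## 2.3 Counting pairs

Fix $W$ and $\mathcal L$ as in Lemma 2.2.1. A *datum* is a pair $D=(V,\nu)$, where $V$ is a closed $A$-stable real subvariety of $W$ and $\nu\in Q$. For a field $k\supset\mathbb R$ and $R\in\mathcal L(k)$, define constructible sets over $k$:
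$$P_D(R)=\{(v,N)\mid v\in V^R,\ N\in\mathfrak a^R\text{ nilpotent},\ \pi(N)=\nu,\ N\cdot v=0\},$$
$$P^0_D(R)=\{(v,N)\in P_D(R)\mid R\text{ is a Levi subgroup of }A_v\}.$$
For $R\subset R'$, let $\mathcal N(R',R)$ be the variety of nilpotent elements of $\mathfrak r'$ fixed by $R$. Note that $\mathcal N(R,R)=\{0\}$. Finally, put
$$\widehat P_D(R)=\{(R',X,v,N)\mid R\subset R'\in\mathcal L,\ X\in\mathcal N(R',R),\ (v,N)\in P_D^0(R')\}.$$

**Lemma 2.3.1.** *One has $[P_D(R)]=[\widehat P_D(R)]$ in $K_0(k)$.*

PROOF. Both sets map to $V^R$. By (K2), it suffices to compare their fibres over a point $v$, working over its residue field. Choose over that field a Levi subgroup $R'$ of $B=A_v$ containing $R$. We use the notation of Lemma 1.1.3, and put
$$F=\{Z\in\mathfrak u^{R'}\mid \pi(Z)=\nu\}.$$

We have $\mathfrak b^R=\mathfrak r'^R\oplus\mathfrak m^R\oplus\mathfrak u^{R'}$. The map $\pi$ vanishes on $\mathfrak m$ and on the nilpotent elements of $\mathfrak r'$. By Lemma 1.1.3(iii), addition identifies
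$$\mathcal N(R',R)\times\mathfrak m^R\times F$$
with the fibre of $P_D(R)$.

By Lemma 1.1.3(ii) and (iii), the map
$$(X,m,Z)\longmapsto\big(e^mR'e^{-m},\ \mathrm{Ad}(e^m)X,\ v,\ \mathrm{Ad}(e^m)Z\big)$$
is a bijection from the same product onto the fibre of $\widehat P_D(R)$. Its graph is constructible, so (K1) applies. ∎

**Lemma 2.3.2.** *Let $D$ and $D'$ be two data. Suppose that $[P_D(R)]=[P_{D'}(R)]$ for every $k$ and every $R\in\mathcal L(k)$. Then $[P^0_D(R)]=[P^0_{D'}(R)]$ for every $k$ and every $R\in\mathcal L(k)$.*

PROOF. Attach to $R$ the pair formed by its dimension and its number of geometric components. Only finitely many such pairs occur. A strict inclusion of subgroups increases the pair in the lexicographic order. We argue by descending induction on this pair, for all fields at once.

Project $\widehat P_D(R)$ and $\widehat P_{D'}(R)$ to $\{R'\in\mathcal L\mid R\subset R'\}$. Over a point $R'\neq R$, the fibres are
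$$\mathcal N(R',R)\times P^0_D(R')\qquad\text{and}\qquad\mathcal N(R',R)\times P^0_{D'}(R').$$
By induction they have the same class over the residue field of $R'$. By (K2), the parts of the two sets lying over $R'\ne R$ have the same class.

The two total classes are equal, by Lemma 2.3.1 and the hypothesis. Subtracting, the fibres over $R'=R$ have the same class. These fibres are $P^0_D(R)$ and $P^0_{D'}(R)$. ∎

PROOF OF THEOREM 2.1.2. In each case we choose two data which satisfy the hypothesis of Lemma 2.3.2.

(a) Take $W=\mathfrak a$. For $\mu\in Q$, let $V_\mu$ be the variety of nilpotent elements of $\pi^{-1}(\mu)$. Put $D=(V_{\nu'},\nu)$ and $D'=(V_\nu,\nu')$. For every $R\in\mathcal L(k)$, the sets $P_D(R)$ and $P_{D'}(R)$ consist of commuting pairs of $R$-fixed nilpotent elements. Exchanging the two members of a pair is an isomorphism between them.

(b) Take $W=M\oplus M^*$, $D=(M,\nu)$ and $D'=(M^*,\nu)$. Project $P_D(R)$ and $P_{D'}(R)$ to the coordinate $N$. The fibres are the kernels of $N$ on $M^R$ and on $(M^*)^R$. Since $R$ is reductive, these two spaces are dual to each other, and $N$ acts on them by contragredient maps. The kernels therefore have the same dimension, and (K2) gives $[P_D(R)]=[P_{D'}(R)]$.

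Now let $R$ be the real subgroup of the statement. If $R\notin\mathcal L(\mathbb R)$, there is no vector of the required type on either side. Otherwise, Lemma 2.3.2 and (K3) show that $P^0_D(R)$ has a real point if and only if $P^0_{D'}(R)$ has one. By the remark after Definition 2.1.1, this is the assertion. ∎

# Chapter 3

# Exponential groups

We return to the notation of Section 1.2. Both $\mathfrak g$ and $\mathfrak g^*$ are $A$-modules. All Levi subgroups in this chapter are real.

Two observations will be used repeatedly.

1. If $g=\sigma\exp N$ fixes a vector $v$ of an $A$-module, then $\rho(\sigma)\in A_v$ and $N\in\mathfrak a_v$. By Theorem 1.1.2, $A_v$ has a Levi subgroup $R$ containing $\rho(\sigma)$. The vector $v$ is then of type $(R,\pi(N))$.

2. If $\sigma\exp N\in\widetilde G$ and $\pi(N')=\pi(N)$, then $\sigma\exp N'\in\widetilde G$, because $N'-N\in\mathfrak g$.

**Theorem 3.1.** *For a connected real Lie group $G$, the following conditions are equivalent.*

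(i) *$G$ is exponential.*

(ii) *$Z(X,G)$ is weakly exponential for every ad-nilpotent $X\in\mathfrak g$.*

(iii) *$Z(X,G)$ is weakly exponential for every ad-nilpotent $X\in[\mathfrak g,\mathfrak g]$.*

(iv) *$G_f$ is connected for every $f\in\mathfrak g^*$.*

Clearly (ii) implies (iii). After two preparatory lemmas, the other implications are Lemmas 3.4 to 3.7.

**Lemma 3.2.** *Suppose $G$ is exponential. Let $Y\in\mathfrak a$ be nilpotent, and let $g=\sigma\exp N\in\widetilde G$ centralize $Y$. Then $\Sigma(\sigma)$ meets $\mathfrak a_Y$.*

PROOF. Let $R$ be a Levi subgroup of $A_Y$ containing $\rho(\sigma)$. Then $Y$ is of type $(R,\pi(N))$. By Theorem 2.1.2(a), there is a nilpotent $N'$ with $\pi(N')=\pi(N)$ such that $R$ is a Levi subgroup of $A_{N'}$.

In particular $\sigma$ centralizes $N'$, so $\sigma\exp N'$ is the Jordan decomposition of an element of $\widetilde G$. By Lemma 1.2.2, $\Sigma(\sigma)$ meets $\mathfrak a_{N'}$. By Lemma 1.2.3, it meets $\mathfrak r$, which is contained in $\mathfrak a_Y$. ∎

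For a nilpotent $Y\in\mathfrak a$, let $H$ be its centralizer in $\widetilde G$, so that $\mathfrak h=\mathfrak g\cap\mathfrak a_Y$. The group $H/\Gamma$ is weakly exponential if and only if $\Gamma\exp\mathfrak h$ is dense in $H$.

For $g=\sigma\exp N\in H$, the multiplicity of the eigenvalue $1$ of $\mathrm{Ad}(g)$ on $\mathfrak h$ is $\dim\mathfrak h^\sigma$. Call $g$ *regular* if this multiplicity is constant near $g$. The multiplicity is upper semicontinuous, so regular elements are dense in $H$. The next lemma is classical ([Bo]); we include a proof.

**Lemma 3.3.** *If $g=\sigma\exp N\in H$ is regular, then the Lie algebra $\mathfrak h^\sigma$ is nilpotent.*

PROOF. For small $Z\in\mathfrak h^\sigma$, the map $\mathrm{Ad}(g\exp Z)$ preserves $\mathfrak h^\sigma$ and has no eigenvalue $1$ on $\mathfrak h/\mathfrak h^\sigma$. By regularity it is unipotent on $\mathfrak h^\sigma$.

The element $N$ normalizes $\mathfrak h^\sigma$. So for small $X\in\mathfrak h^\sigma$ we have $\exp(N+X)=\exp N\exp Z$, with $Z\in\mathfrak h^\sigma$ small. Thus $e^{\mathrm{ad}(N+X)}$ is unipotent on $\mathfrak h^\sigma$. The eigenvalues of $\mathrm{ad}(N+X)$ are small, so $\mathrm{ad}(N+X)$ is nilpotent on $\mathfrak h^\sigma$.

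This is a polynomial condition on $X$, so it holds for all $X\in\mathfrak h^\sigma$. Replace $X$ by $tX$, divide by $t$, and let $t\to\infty$. Then $\mathrm{ad}\,X$ is nilpotent on $\mathfrak h^\sigma$, and Engel's theorem applies. ∎

**Lemma 3.4.** *(i) implies (ii).*

PROOF. Let $X\in\mathfrak g$ be ad-nilpotent, and let $Y\in\mathfrak a$ be its nilpotent part. The semisimple part of $X$ commutes with $\mathfrak g$, so $Z(X,G)=H/\Gamma$. It suffices to show that every regular $g=\sigma\exp N\in H$ lies in $\Gamma\exp\mathfrak h$.

Put $\mathfrak c=\mathfrak a_Y^\sigma$. Then $[\mathfrak c,\mathfrak c]\subset\mathfrak h^\sigma$, so $\mathfrak c$ is solvable by Lemma 3.3. By Lemma 3.2, there are a semisimple $S\in\mathfrak c$ and $\gamma\in\Gamma$ with $\exp S=\sigma\gamma_s$. By Lemma 1.2.2(i),
$$X'=S+N+N_\gamma\in\mathfrak g\cap\mathfrak c=\mathfrak h^\sigma.$$

The map $\mathrm{ad}\,X'$ sends $\mathfrak c$ into the nilpotent algebra $\mathfrak h^\sigma$, so it is nilpotent on $\mathfrak c$. The map $\mathrm{ad}(N+N_\gamma)$ is nilpotent too. By Lie's theorem, their difference $\mathrm{ad}\,S$ is nilpotent on $\mathfrak c$. Being semisimple, it vanishes on $\mathfrak c$.

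Hence $[S,N]=0$, and $g\gamma=\exp X'$ with $X'\in\mathfrak h$. ∎

**Lemma 3.5.** *(iii) implies (i).*

PROOF. Let $g=\sigma\exp N\in\widetilde G$, and let $R$ be a Levi subgroup of $A_N$ containing $\rho(\sigma)$. Then $N$ is of type $(R,0)$. By Theorem 2.1.2(a), there is a nilpotent element
$$Y\in\pi^{-1}(0)=[\mathfrak g,\mathfrak g]$$
of type $(R,\pi(N))$. Choose a nilpotent $N'\in\mathfrak a_Y^R$ with $\pi(N')=\pi(N)$. Then $g'=\sigma\exp N'$ lies in the centralizer $H$ of $Y$ in $\widetilde G$.

We have $\mathfrak h=\mathfrak h^\sigma+(\mathrm{Ad}(g')^{-1}-1)\mathfrak h$. Therefore the map
$$H\times\mathfrak h^\sigma\to H,\qquad(h,Z)\mapsto h\,g'\exp(Z)\,h^{-1}$$
is a submersion at $(1,0)$. The set $\Gamma\exp\mathfrak h$ is invariant under conjugation, and by (iii) it is dense in $H$. So there are arbitrarily small $Z\in\mathfrak h^\sigma$ such that
$$g'\exp(Z)\,\gamma=\exp X\qquad\text{for some }\gamma\in\Gamma,\ X\in\mathfrak h.$$

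Put $\mathfrak c=\mathfrak a_Y^\sigma$. Since $\mathrm{ad}\,N'$ is nilpotent, the exponential map of the analytic subgroup with Lie algebra $\mathfrak c$ is a local diffeomorphism at $N'$. Thus $\exp N'\exp Z=\exp Z'$, with $Z'\in\mathfrak c$ close to $N'$. The semisimple part $T$ of $Z'$ lies in $\mathfrak c$ and has small eigenvalues. The semisimple part of $g'\exp Z$ is $\sigma\exp T$.

By Lemma 1.2.2(ii), the semisimple part $X_s$ of $X$ lies in $\Sigma(\sigma\exp T)$. It also lies in $\mathfrak a_Y$. For $Z$ small enough, Lemma 1.2.4 gives
$$X_s-T\in\Sigma(\sigma)\cap\mathfrak a_Y.$$
By Lemma 1.2.3, $\Sigma(\sigma)$ meets $\mathfrak r$, which is contained in $\mathfrak a_N$. By Lemma 1.2.2, the image of $g$ in $G$ is an exponential. ∎

**Lemma 3.6.** *(i) implies (iv).*

PROOF. Let $f\in\mathfrak g^*$ and $g=\sigma\exp N\in\widetilde G_f$. Let $R$ be a Levi subgroup of $A_f$ containing $\rho(\sigma)$. By Theorem 2.1.2(b), there is $v\in\mathfrak g$ of type $(R,\pi(N))$. Choose a nilpotent $N'\in\mathfrak a_v^R$ with $\pi(N')=\pi(N)$.

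Let $v=T+Y$ be the Jordan decomposition in $\mathfrak a$, with $T$ semisimple and $Y$ nilpotent. The elements $T$, $Y$ and $N'$ commute with each other and are fixed by $\sigma$. So for real $t$, the element
$$\sigma\exp(N')\exp(tv)=(\sigma\exp tT)\exp(N'+tY)$$
lies in $\widetilde G$ and centralizes $Y$. The right-hand side is its Jordan decomposition.

By Lemma 3.2, there is $S_t\in\Sigma(\sigma\exp tT)\cap\mathfrak a_Y$. For small $t>0$, Lemma 1.2.4 shows that $S_t-tT$ lies in $\Sigma(\sigma)$ and commutes with $T$. It also commutes with $Y$, so it lies in $\mathfrak a_v$. By Lemma 1.2.3, there is $S\in\Sigma(\sigma)\cap\mathfrak r$, and then $S\in\mathfrak a_f$.

Let $\exp S=\sigma\gamma_s$, and consider the path
$$t\longmapsto\exp(tS)\exp\big(t(N+N_\gamma)\big),\qquad0\le t\le1.$$
It joins $1$ to $g\gamma$. It fixes $f$, since $S$ and $N$ lie in $\mathfrak a_f$ and $N_\gamma$ is central. It lies in $\widetilde G=\ker p$, by Lemma 1.2.2(i). Hence $G_f=\widetilde G_f/\Gamma$ is connected. ∎

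**Lemma 3.7.** *(iv) implies (i).*

PROOF. Let $g=\sigma\exp N\in\widetilde G$. Let $D$ be a maximal torus, defined over $\mathbb R$, of the common centralizer of $\rho(\sigma)$ and $N$ in $A$. Choose a real $T\in\mathfrak d$ on which distinct weights of $D$ in $E_{\mathbb C}$ take distinct values. Then $T$ and $D$ have the same centralizer.

Put $v=T+N$. The group $A_v=A_T\cap A_N$ contains $\rho(\sigma)$, and $D$ is central in it. Let $R$ be a Levi subgroup of $A_v$ containing $\rho(\sigma)$. Then $D$ is a central torus of $R$, and $v$ is of type $(R,\pi(N))$.

By Theorem 2.1.2(b), there is $\hat f\in\mathfrak a^*$ of type $(R,\pi(N))$. Let $f$ be its restriction to $\mathfrak g$. The group $A$ acts trivially on $(\mathfrak a/\mathfrak g)^*$. So $a\mapsto a\hat f-\hat f$ is a homomorphism from $A_f$ to this vector group, with kernel $A_{\hat f}$. It is trivial on every reductive subgroup. Therefore $R$ is also a Levi subgroup of $A_f$.

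Choose a nilpotent $N'\in\mathfrak a_f^R$ with $\pi(N')=\pi(N)$. Then $g'=\sigma\exp N'$ lies in $\widetilde G_f$. By (iv), $g'\gamma$ lies in the identity component of $\widetilde G_f$ for some $\gamma\in\Gamma$. Since $N'+N_\gamma\in\mathfrak a_f$, the element $\sigma\gamma_s$ lies in the analytic subgroup of $\widetilde A$ with Lie algebra $\mathfrak a_f$.

Write $\mathfrak a_f=\mathfrak r\oplus\mathfrak u$, and let $R_1\subset\widetilde A$ be the analytic subgroup with Lie algebra $\mathfrak r$. Then
$$\sigma\gamma_s=r\exp Z,\qquad r\in R_1,\ Z\in\mathfrak u.$$
The matrix $\rho(\gamma_s)$ is semisimple and central in $A_f$, so it lies in $R$. Hence $\rho(\sigma\gamma_s)\in R$, which forces $Z=0$. Thus $\sigma\gamma_s\in R_1$.

It follows that the semisimple matrix $\rho(\sigma\gamma_s)$ lies in the Zariski identity component $R^0$. So it lies in a maximal torus $D'$ of $R^0$. This torus contains the central torus $D$, and it centralizes $\rho(\sigma)$ and $N$. By maximality, $D'=D$. A connected reductive group with a central maximal torus is that torus, so $R^0=D$.

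Consequently $R_1=\exp\mathfrak d$, and $\Sigma(\sigma)$ meets $\mathfrak d$, which is contained in $\mathfrak a_N$. By Lemma 1.2.2, the image of $g$ in $G$ is an exponential. ∎

This completes the proof of Theorem 3.1.

# Chapter 4

# Consequences and an example

**Corollary 4.1.** *Let $G$ be a connected Lie group which is complex or amenable. Then $G$ is exponential if and only if $Z(X,G)$ is connected for every ad-nilpotent $X\in[\mathfrak g,\mathfrak g]$.*

PROOF. The groups $Z(X,G)$ are again complex, respectively amenable. A weakly exponential group is connected. A connected Lie group is weakly exponential if and only if its quotient by the radical is ([Ho-Mu]). Here that quotient is complex semisimple, respectively compact, and so is weakly exponential. The stated condition is therefore condition (iii) of Theorem 3.1. ∎

**Corollary 4.2.** *A connected and simply connected Lie group is exponential if and only if all its coadjoint orbits are simply connected.*

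PROOF. For such a group, $\pi_1(G/G_f)\simeq\pi_0(G_f)$. ∎

The next statement reduces the question for a semidirect product to groups of smaller dimension. The group $L$ need not be reductive or algebraic.

**Corollary 4.3.** *Let $V$ be a finite dimensional real representation of a connected Lie group $L$. Then $G=L\ltimes V$ is exponential if and only if $L_f$ is exponential for every $f\in V^*$.*

PROOF. We use the usual description of the coadjoint orbits of a semidirect product ([Ra]). Let $(\lambda,f)\in\mathfrak l^*\oplus V^*$. The subgroup $V$ fixes $f$ and translates $\lambda$, through a linear map from $V$ onto the annihilator of $\mathfrak l_f$. So $G_{(\lambda,f)}$ is an extension of the stabilizer of $\lambda|_{\mathfrak l_f}$ in $L_f$ by a vector subspace of $V$.

Hence $G$ satisfies (iv) if and only if, for every $f$, all stabilizers of $L_f$ in $\mathfrak l_f^*$ are connected. The case $\lambda=0$ includes the connectedness of $L_f$. By Theorem 3.1, the condition says that every $L_f$ is exponential. ∎

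**Example 4.4.** Let $L=SU(2)\times\mathbb R$ act on $V^*=\mathbb C^2\oplus\mathbb C^2$ by
$$(a,t)\cdot(x,y)=\big(e^{it}a(x+ty),\ e^{it}ay\big).$$
Suppose $(a,t)$ fixes $(x,y)$, with $y\neq0$. The unitary map $b=e^{it}a$ satisfies $by=y$ and $bx+ty=x$. Taking the scalar product with $y$ gives $t=0$, and then $a=1$. For $x\ne0$, the stabilizer of $(x,0)$ is isomorphic to $\mathbb R$. The stabilizer of $0$ is $L$. All these groups are exponential, so the simply connected group $G=L\ltimes V$, of dimension $12$, is exponential.

This group is not splittable. Adjoining the nilpotent part of the generator of $\mathbb R$ gives the simply connected splittable group $G'=(SU(2)\times\mathbb R^2)\ltimes V$, where
$$(a,t,t')\cdot(x,y)=\big(e^{it}a(x+t'y),\ e^{it}ay\big).$$
If $(x,y)$ is a basis of $\mathbb C^2$, its stabilizer is given by $t'=0$ and $e^{it}a=1$. It is isomorphic to $\mathbb Z$, so $G'$ is not exponential. Thus the exponentiality of $G$ cannot be read off from that of its splittable enlargement $G'$.

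# References

[Be] P. Bernat et al., *Représentations des groupes de Lie résolubles*, Dunod, 1972.

[Bo] N. Bourbaki, *Groupes et algèbres de Lie*, Chapitre VII, §4.

[Br-Mo] J. Bryan, A. Morrison, Motivic classes of commuting varieties via power structures, arXiv:1206.5864.

[CL-Lo] A. Chambert-Loir, F. Loeser, Motivic height zeta functions, *Amer. J. Math.* 138 (2016).

[Cha] P. Chatterjee, Surjectivity of power maps of real algebraic groups, *Adv. Math.* 226 (2011).

[Che] C. Chevalley, *Théorie des groupes de Lie II : Groupes algébriques*, Hermann, 1951.

[Da-Ma] S. G. Dani, A. Mandal, On the surjectivity of the power maps of a class of solvable groups, arXiv:1608.02701.

[Da-Mc] S. G. Dani, M. McCrudden, A criterion for exponentiality in certain Lie groups, *Math. Z.* 238 (2001).

[Di] J. Dixmier, L'application exponentielle dans les groupes de Lie résolubles, *Bull. Soc. Math. France* 85 (1957).

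[Dj-Ho] D. Ž. Đoković, K. H. Hofmann, The surjectivity question for the exponential function of real Lie groups: a status report, *J. Lie Theory* 7 (1997), 171–199.

[Dj-Ng] D. Ž. Đoković, Nguyen Q. Thang, On the exponential map of almost simple real algebraic groups, *J. Lie Theory* 5 (1995).

[Ho] K. H. Hofmann, A memo on the exponential function and regular points, *Arch. Math.* 59 (1992).

[Ho-Mu] K. H. Hofmann, A. Mukherjea, On the density of the image of the exponential function, *Math. Ann.* 234 (1978).

[Is] I. M. Isaacs, *Character Theory of Finite Groups*, Academic Press, 1976.

[Mc-Pa] C. McCrory, A. Parusiński, Virtual Betti numbers of real algebraic varieties, *C. R. Math. Acad. Sci. Paris* 336 (2003).

[Mo] G. D. Mostow, Fully reducible subgroups of algebraic groups, *Amer. J. Math.* 78 (1956).

[Ne] K.-H. Neeb, Weakly exponential Lie groups, *J. Algebra* 179 (1996).

[Py] V. S. Pyasetskii, Linear Lie groups acting with finitely many orbits, *Funct. Anal. Appl.* 9 (1975).

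[Ra] J. H. Rawnsley, Representations of a semi-direct product by quantization, *Math. Proc. Cambridge Philos. Soc.* 78 (1975).

[Sa] M. Saito, Sur certains groupes de Lie résolubles, *Sci. Papers Coll. Gen. Ed. Univ. Tokyo* 7 (1957).

[Wü1] M. Wüstner, On the exponential function of real splittable and real semisimple Lie groups, *Beiträge Algebra Geom.* 39 (1998), 37–46.

[Wü2] M. Wüstner, On the surjectivity of the exponential function of solvable Lie groups, *Math. Nachr.* 192 (1998).

[Wü3] M. Wüstner, A connected Lie group equals the square of the exponential image, *J. Lie Theory* 13 (2003), 307–309.
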